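\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\hP}{\widehat{\mathcal{P}}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\uN}{\underline{N}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ex}{\mathrm{ext}}
\newcommand{\af}{\mathrm{aff}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
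\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Counterexamples to Andersen's conjecture]{Parabolic periodicity and counterexamples to Andersen's conjecture on tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen conjectured that, in the lowest $p^2$-alcove, the indecomposable tilting modules of a reductive group in characteristic $p$ have the same characters as their quantum analogues. We show that this fails for $\SL_n$, for every $n\geq4$ and every prime $p\geq n$. It also fails for all large $p$ in every simple type other than $A_1$, $A_2$, $B_2$, $B_3$ and $G_2$. The method is to translate weights by central weights of a Levi subgroup and pass to the limit, as in the theory of parabolic semiinfinite sheaves.
\end{abstract}

\maketitle

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{Characters of tilting modules}

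Let $G$ be a simply connected simple algebraic group over an algebraically closed field of characteristic $p$. Denote by $h$ its Coxeter number, by $\rho$ the half-sum of its positive roots, and by $\alpha_0^\vee$ its highest coroot. A dominant weight $\lambda$ determines an indecomposable tilting $G$-module $\T(\lambda)$, and also an indecomposable tilting module $\T_q(\lambda)$ for Lusztig's quantum group at a complex primitive $p$-th root of unity. The character of $\T_q(\lambda)$ is given by Soergel's formula \cite{So97,So98}. The following conjecture \cite{An98,An00} predicts a range in which that formula also applies to $G$.

\begin{conj}[Andersen]\label{conj:A}
If $p\geq h$ and $\la\lambda+\rho,\alpha_0^\vee\ra<p^2$, then $\ch\T(\lambda)=\ch\T_q(\lambda)$.
\end{conj}

For $p\geq2h-2$ this implies Lusztig's conjecture on simple characters. Williamson's counterexamples to the latter \cite{Wi} therefore disprove Conjecture~\ref{conj:A} for certain primes, which grow exponentially with the rank. For a fixed group they concern only finitely many primes, since Lusztig's conjecture holds for $p$ large \cite{AJS}.

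There is no such asymptotic theorem for Conjecture~\ref{conj:A}, the difficulty being that the number of alcoves involved grows with $p$. The characters $\ch\T(\lambda)$ are known in terms of $p$-Kazhdan--Lusztig polynomials \cite{AMRW}, but to our knowledge it has remained open whether, for each fixed $G$, the conjecture holds once $p$ is large enough.

\subsection{Counterexamples}

We answer this question negatively. In type $A$ the counterexamples are explicit, and exist for every prime allowed in the conjecture.

\begin{thm}\label{thm:A}
Let $G=\SL_n$ with $n\geq4$, and let $p\geq n$ be a prime. For any integer $a$ with $\frac{p+3}{2}\leq a\leq p-1$, the weight $\lambda=(ap-2)\varpi_2$ satisfies $\la\lambda+\rho,\alpha_0^\vee\ra<p^2$ and $\ch\T(\lambda)\neq\ch\T_q(\lambda)$.
\end{thm}

The first instance is $G=\SL_4$, $p=5$, $\lambda=18\varpi_2$. In other types we prove the following.

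\begin{thm}\label{thm:B}
Assume that $G$ is not of type $A_1$, $A_2$, $B_2$, $B_3$ or $G_2$. There are constants $c\leq\frac23$ and $C$, depending only on the root system, such that for every sufficiently large prime $p$ some dominant weight $\lambda$ satisfies
\[
\la\lambda+\rho,\alpha_0^\vee\ra\leq cp^2+Cp
\qquad\text{and}\qquad
\ch\T(\lambda)\neq\ch\T_q(\lambda).
\]
For $G=\SL_{2r}$ one can take $c=1/r$.
\end{thm}

So the conjecture cannot be repaired by taking $p$ large, even if $p^2$ is replaced by $\epsilon p^2$ with $\epsilon>0$ independent of $G$. We do not know whether a constant $\epsilon$ depending on $G$ would suffice. The conjecture is true in type $A_1$, and we make no claim about the four other excluded types. The lower bound on $p$ in Theorem~\ref{thm:B} is not explicit.

\subsection{Contents}

Fix a maximal Levi subgroup $M$, and let $\varpi$ be the fundamental weight orthogonal to its roots. We study tilting characters along the progressions $\lambda+\theta p\varpi$, with $\theta\to\infty$. We evaluate them at an element of order dividing $2p$ in a principal $\SL_2$ of $M$, multiplied by a variable central element of $M$. This produces Laurent polynomials in one variable.
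\begin{enumerate}
\item In Section~\ref{sec:W} we show that the antispherical Kazhdan--Lusztig basis has a limit under translation by $\varpi$.
\item In Section~\ref{sec:tilt} we transfer this to quantum tilting characters. We also show that if the principal $\SL_2$ of $M$ commutes with a second $\SL_2$, then the evaluation of $\ch\T(\lambda)$ is a nonnegative combination of \emph{tilting} characters of the second $\SL_2$.
\item In Section~\ref{sec:SL4} we prove Theorem~\ref{thm:A}. The evaluations of quantum characters are concave in $\theta$, hence too small to be such combinations. This section does not use the limit statements.
\item In Section~\ref{sec:rec} we prove that, in any type, the quantum characters along a suitable progression obey the three-term recurrence of \emph{Weyl} characters of $\SL_2$.
\item In Section~\ref{sec:large} we deduce Theorem~\ref{thm:B}. The two descriptions are incompatible once the highest weight for the second $\SL_2$ is slightly larger than $p^2$, and this can happen well inside the lowest $p^2$-alcove of $G$.
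\end{enumerate}

\subsection{Relation to earlier work}

The limit procedure is the combinatorial form of the construction of Riche and Situ \cite{RS}, who pass from Iwahori to parabolic semiinfinite equivariance by translating deeply in the center of a Levi subgroup. We use their quarterinfinite length, and the operator in the proof of Proposition~\ref{prop:limit} is modelled on their colimit formula for Raskin's equivalence \cite[\S4.1]{RS}. The module in which the limits live is due to Lusztig \cite{Lu97}. Stabilization results of this kind go back to \cite{Lu80} in the Borel case, and appear in \cite{BL} for parabolic subgroups. Evaluation through a principal $\SL_2$ is a standard tool in the study of fusion rings \cite{GM,AP}.

Our choice of weights was guided by the description of the cohomology of tilting modules on the open orbit in its support. It is an irreducible vector bundle in the quantum case \cite{Be}, and a tilting vector bundle in the modular case; the latter was conjectured in \cite{AHR} and proved by Achar and Hardesty \cite{AH}. This suggests looking for weights at which the \emph{centralizer} of a nilpotent element leaves its own lowest alcove. Our proofs do not use these results. For $\SL_4$, the appearance of $\SL_2$-characters parallels that of Chebyshev polynomials in affine Temperley--Lieb algebras \cite{FG}.

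\section{Affine Weyl group and periodic module}\label{sec:W}

\subsection{Roots and weights}

Let $\X$ be the weight lattice, $\Phi\supset\Phi^+$ the roots and positive roots, and $(W,S)$ the Weyl group. We write $\mu\leq\lambda$ if $\lambda-\mu$ is a nonnegative real combination of simple roots.

Fix a simple root $\alpha_*$, with fundamental weight $\varpi$ and fundamental coweight $\varpi^\vee$, and set $J=S\smallsetminus\{s_{\alpha_*}\}$. Let $\Phi_J$ and $W_J$ be the corresponding root subsystem and parabolic subgroup, $2\rho_J^\vee$ the sum of the positive coroots of $\Phi_J$, and ${}^JW$ the set of minimal representatives for $W_J\backslash W$.

We also fix a positive multiple $\beta^\vee$ of $\varpi^\vee$ in the coroot lattice, and set
\[
\deg(\mu)=\la\mu,\beta^\vee\ra,\qquad b=\deg(\varpi).
\]
The degree vanishes on $\Phi_J$ and is positive on $\Phi^+\smallsetminus\Phi_J$. For $w\in W$ we have $|\deg(w\varpi)|\leq b$, and $\deg(w\varpi)=b$ if and only if $w\in W_J$. Moreover, for fixed $\lambda$ and $d$,
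\begin{equation}\label{eq:finite}
\{\mu\in\X \mid \mu\text{ is $J$-dominant},\ \mu\leq\lambda,\ \deg\mu\geq d\}\ \text{ is finite.}
\end{equation}

\subsection{Affine Weyl group}

\subsubsection{Alcoves}

The group $W_\ex=W\ltimes\X$ acts on $\X\otimes\mathbb{R}$ and contains $W_\af=W\ltimes\Z\Phi$. We write $t_\lambda$ for the translation by $\lambda$. For $x\in W_\ex$ we denote by $\dot x\in W$ its linear part, and set $\deg(x)=\deg(x(0))$.

The walls are the hyperplanes $\la-,\alpha^\vee\ra=k$ with $\alpha\in\Phi$ and $k\in\Z$. Those with $\alpha\in\Phi_J$ are called \emph{$J$-walls}. Let $A$ be the fundamental alcove. The length $\ell(x)$, resp.~$\ell_J(x)$, is the number of walls, resp.~$J$-walls, separating $A$ from $xA$. Let ${}^SW_\ex$, resp.~${}^JW_\ex$, be the set of $x$ such that $xA$ is dominant, resp.~$J$-dominant. We set
\[
W_{J,\af}=W_J\ltimes\Z\Phi_J,\qquad \sT=\{x\in W_\ex\mid\ell_J(x)=0\},\qquad t=t_\varpi.
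\]
Multiplication is a bijection $W_{J,\af}\times\sT\to W_\ex$, and $\sT$ has finitely many elements of each degree. The element $t$ centralizes $W_{J,\af}$, and $t\sT=\sT$.

\subsubsection{Quarterinfinite length}

Following \cite[\S2.2.2]{RS}, set $\ell^J(x)=\ell(t^jx)-\ell(t^j)$ for $j\gg0$. Counting walls, for any point $\mathbf a\in A$ we find
\[
\ell^J(x)=\ell_J(x)+\sum_{\alpha\in\Phi^+\smallsetminus\Phi_J}\lfloor\la x\mathbf a,\alpha^\vee\ra\rfloor.
\]
The sum is unchanged if $x$ is multiplied on the left by an element of $W_{J,\af}$. Hence
\begin{equation}\label{eq:length}
\ell^J(ux)=\ell_J(u)+\ell^J(x)\qquad\text{for $u\in W_{J,\af}$ and $x\in\sT$.}
\end{equation}

\subsection{Two modules over the Hecke algebra}

Let $\sH$ be the Hecke algebra of $W_\ex$ over $\Z[v^{\pm1}]$, normalized by $(H_s+v)(H_s-v^{-1})=0$. Its bar involution satisfies $\overline H_s=H_s+v-v^{-1}$.

The \emph{antispherical module} $\sN$ is the right $\sH$-module induced from the character $H_s\mapsto-v$ of the finite Hecke algebra. It has a standard basis $(N_x)$ and a bar-invariant Kazhdan--Lusztig basis
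\[
\uN_x=N_x+\sum_{y<x}n_{y,x}N_y,\qquad n_{y,x}\in v\Z[v],
\]
both indexed by ${}^SW_\ex$; see \cite[\S3]{So97}. If $y\leq x$ in ${}^SW_\ex$, then $y(0)\leq x(0)$.

The \emph{periodic module} $\sP$ of \cite{Lu97} is free with basis $(P_x)_{x\in\sT}$. We extend this notation by setting $P_{ux}=(-v)^{\ell_J(u)}P_x$ for $u\in W_{J,\af}$. For $x\in W_\ex$, $\omega$ of length $0$ and $s$ an affine simple reflection, the action is given by $P_xH_\omega=P_{x\omega}$ and
\[
P_xH_s=\begin{cases}P_{xs}&\text{if }\ell^J(xs)>\ell^J(x);\\
P_{xs}+(v^{-1}-v)P_x&\text{otherwise.}\end{cases}
\]
To see that this is an action, consider first the same formulas on a free module with basis $(E_x)_{x\in W_\ex}$. On any finite set of indices they become the regular representation after left multiplication by a large power of $t$. By \eqref{eq:length}, the elements $E_{rx}+vE_x$, with $r$ a simple reflection of $W_{J,\af}$ and $\ell_J(rx)>\ell_J(x)$, span a submodule. The quotient is $\sP$.

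The map $\sigma\colon P_x\mapsto P_{tx}$ is an automorphism of the $\sH$-module $\sP$. We let $\hP$ be the module of formal sums of the $P_x$ with degrees bounded above. A sequence in $\hP$ \emph{converges} if its degrees are uniformly bounded above and each coefficient is eventually constant.

A subscript $1$ denotes specialization at $v=1$. We consider the linear maps
\begin{gather*}
\Psi\colon\sN\to\sP,\qquad N_y\mapsto P_y,\\
\pi\colon\sN_1\to\sP_1,\qquad N_y\mapsto\sum_{w\in{}^JW}(-1)^{\ell(w)}P_{wy}.
\end{gather*}

\begin{lem}\label{lem:near}
Fix $\lambda\in\X$. Let $(n_\theta)$ be a sequence in $\sN$ such that $n_\theta$ involves only elements $N_y$ with $y(0)\leq\lambda+\theta\varpi$.
\begin{enumerate}
\item For each $d$ there is a finite set $E\subset{}^JW_\ex$, independent of $\theta$, such that every $y$ occurring in $n_\theta$ with $\deg y\geq\theta b-d$ lies in $t^\theta E$.
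\item For any $H\in\sH$, we have $\sigma^{-\theta}(\Psi(n_\theta H)-\Psi(n_\theta)H)\to0$.
\item At $v=1$, we have $\sigma^{-\theta}(\pi(n_\theta)-\Psi(n_\theta))\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:finite}.

For (2), note that $\Psi(N_yH_s)=P_yH_s$ unless the wall between $yA$ and $ysA$ is $\la-,\alpha_*^\vee\ra=0$. Hence $\Psi(N_yH)=P_yH$ for $y\in t^\theta E$ and $\theta$ large. The other terms are negligible, because $H$ raises degrees by a bounded amount in both modules.

For (3), we always have $\deg(wy)\leq\deg(y)$ when $y\in{}^SW_\ex$. If $y\in t^\theta E$ and $w\notin W_J$, then $\deg(wy)-\theta b$ tends to $-\infty$ with $\theta$.
\end{proof}

\subsection{Stabilization}

Let $\sP'\subset\sP$ be the span of the $P_x$ with $\dot x\notin W_J$, and let $\hP'$ be its completion.

\begin{lem}\label{lem:walk}
Let $w=t^ju$ with $u\in W_{J,\af}$. Assume that $\la-,\alpha^\vee\ra$ is positive on $wA$ for all $\alpha\in\Phi^+\smallsetminus\Phi_J$. Let $x\in\sT$.
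\begin{enumerate}
\item The element $P_x\overline H_w$ involves only $P_y$ with $\deg y\leq\deg(xw)$.
\item If $\dot x\notin W_J$, then $P_x\overline H_w\in\sP'$.
\item If $\dot x\in W_J$, then $P_x\overline H_w\in(-v^{-1})^{\ell_J(u)}\sigma^jP_x+\sP'$.
\end{enumerate}
\end{lem}

\begin{proof}
For $y\in\sT$, the element $P_y\overline H_s$ equals:
\begin{itemize}
\item $-v^{-1}P_y$, if the step from $yA$ to $ysA$ crosses a $J$-wall;
\item $P_{ys}+(v-v^{-1})P_y$, if it crosses another wall in the positive direction;
\item $P_{ys}$, otherwise.
\end{itemize}
Choose a reduced expression $w=s_1\cdots s_l\omega$. Then $P_x\overline H_w$ is a sum over walks $x=y_0,\dots,y_l$ in $\sT$. At each step the walk either crosses the wall, or stays in place at a $J$-wall (a \emph{bounce}), or stays in place instead of crossing another wall positively (a \emph{fold}). Set $w_k=y_ks_{k+1}\cdots s_l\omega$, so that $w_0=xw$ and the walk contributes a multiple of $P_{w_l}$. A crossing gives $w_k=w_{k-1}$. Otherwise $w_k=rw_{k-1}$, where $r$ is the reflection in the wall that was met.

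The $k$-th step of the minimal gallery from $A$ to $wA$ crosses a wall $\la-,\gamma^\vee\ra=n$ in the direction of increasing $\gamma^\vee$. By assumption $\gamma\in\Phi^+\cup\Phi_J$, and we have $\la w(0),\gamma^\vee\ra\geq n$. The wall met by the walk is the image of this one under $w_{k-1}w^{-1}$. Let $\alpha$ be the corresponding image of $\gamma$. Since $\dot w\varpi=\varpi$, at a fold or a bounce we have
\[
w_k(0)=w_{k-1}(0)-(\la w(0),\gamma^\vee\ra-n)\alpha,\qquad
\dot w_k\varpi=\dot w_{k-1}\varpi-\la\varpi,\gamma^\vee\ra\alpha.
\]
Here $\deg\alpha=0$ for a bounce and $\deg\alpha>0$ for a fold. So $\deg(w_k)$ and $\deg(\dot w_k\varpi)$ are nonincreasing in $k$, which proves (1) and (2).

As long as $\dot w_{k-1}\in W_J$, we have $\alpha\in\Phi_J$ if and only if $\gamma\in\Phi_J$, and a fold strictly decreases $\deg(\dot w_k\varpi)$. Thus in case (3) the only walk ending outside $\sP'$ is the one without folds. It has $\ell_J(u)$ bounces, and ends at the element of $\sT$ lying in $W_{J,\af}xw=W_{J,\af}t^jx$.
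\end{proof}

\begin{prop}\label{prop:limit}
For any $x\in{}^JW_\ex$, the sequence $\sigma^{-\theta}\Psi(\uN_{t^\theta x})$ converges in $\hP$ as $\theta\to\infty$. Its limit is $0$ if $x\notin\sT$.
\end{prop}

\begin{proof}
\textit{Step 1.} Consider the operator $R(n)=\sigma^{-1}n\overline H_t$ on $\hP$. By Lemma~\ref{lem:walk}, it does not raise degrees, it preserves $\hP'$ and strictly lowers degrees there, and it induces the identity on $\hP/\hP'$. Hence $R^j(n)$ converges for every $n$, and the only fixed point of $R$ in $\hP'$ is $0$.

Set $a_\theta=\sigma^{-\theta}\Psi(\overline N_{t^\theta})$. We have $\overline N_{t^{\theta+1}}=\overline N_{t^\theta}\overline H_t$, so $a_{\theta+1}-R(a_\theta)\to0$ by Lemma~\ref{lem:near}(2). Modulo terms of degree $<-d$ we thus have $a_\theta\equiv R^{\theta-\theta_0}(a_{\theta_0})$ for $\theta\geq\theta_0$, where $\theta_0$ depends on $d$. So $a_\theta$ converges to a fixed point $a$ of $R$.

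\textit{Step 2.} For $x\in W_\ex$ set $\iota_x=\sigma^{-j}a\overline H_{t^jx}$ with $j\gg0$. This is independent of $j$, because $H_{t^{j+1}x}=H_tH_{t^jx}$ and $a\overline H_t=\sigma a$. For $x\in{}^JW_\ex$, Lemma~\ref{lem:near}(2) gives
\begin{equation}\label{eq:iota}
\iota_x=\lim_{\theta\to\infty}\sigma^{-\theta}\Psi(\overline N_{t^\theta x}).
\end{equation}

Let $u\in W_{J,\af}$. For $j\gg0$ the elements $H_t$ and $H_{t^ju}$ commute, both products being $H_{t^{j+1}u}$. So $\iota_u$ is fixed by $R$. By Lemma~\ref{lem:walk} it is congruent to $(-v^{-1})^{\ell_J(u)}a$ modulo $\hP'$, hence equal to it. For $x\in\sT$ and $j\gg0$, \eqref{eq:length} gives $H_{t^{2j}ux}=H_{t^ju}H_{t^jx}$. Therefore
\[
\iota_{ux}=(-v^{-1})^{\ell_J(u)}\iota_x.
\]
In other words there is a map $\iota\colon\sP\to\hP$, semilinear for $v\mapsto v^{-1}$, with $\iota(P_x)=\iota_x$ for \emph{all} $x\in W_\ex$.

\textit{Step 3.} Let $x\in\sT$. By \eqref{eq:iota} and \eqref{eq:length}, $\iota(P_x)-P_x$ involves only $P_y$ with $\deg y\leq\deg x$ and $\ell^J(y)<\ell^J(x)$. So $\iota$ acts unitriangularly on the finite-rank subquotient of $\sP$ spanned by the degrees in any bounded interval. An $\iota$-fixed element of this subquotient with coefficients in $v\Z[v]$ is zero, as one sees by looking at a term with $\ell^J$ maximal.

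Now let $x\in{}^JW_\ex$, and take the interval $[-d,\deg x]$. By bar invariance of $\uN_{t^\theta x}$, Lemma~\ref{lem:near}(1) and \eqref{eq:iota}, the image of $\sigma^{-\theta}\Psi(\uN_{t^\theta x})$ is fixed by $\iota$ for $\theta$ large. It lies in $P_x+\sum_{y\in\sT}v\Z[v]P_y$, so it is independent of $\theta$. If $x\notin\sT$, then $P_x$ itself has coefficients in $v\Z[v]$, so this image vanishes.
\end{proof}

\section{Tilting characters}\label{sec:tilt}

In this section $p>h$ is a prime. We use the dot action $(t_\nu w)\cdot\mu=w(\mu+\rho)+p\nu-\rho$, and set $\tau(\lambda)=\ch\T_q(\lambda)$. For any $\mu\in\X$ we write $\chi(\mu)$, resp.~$\chi^J(\mu)$, for the character given by Weyl's formula for $G$, resp.~for the Levi subgroup attached to $J$.

\subsection{Quantum tilting modules}

We use the following known results.
\begin{enumerate}
\item[(Q1)] Tensor products of quantum tilting modules are tilting, and so are their restrictions to Levi subalgebras \cite{Pa,AP}.
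\item[(Q2)] Let $\xi$ lie in the closed fundamental alcove for the dot action, with stabilizer $W_\xi\subset W_\af$. If $x\in{}^SW_\ex$ is maximal in $xW_\xi$, then
\[
|W_\xi|\,\tau(x\cdot\xi)=\sum_yn_{y,x}(1)\,\chi(y\cdot\xi),
\]
where $n_{x,x}=1$; see \cite[\S7]{So97} and \cite{So98}. Every dominant weight $\lambda$ is such an $x\cdot\xi$: one chooses $x$ so that $\lambda$ lies in the lower closure of the alcove containing $x\cdot0$. We need this formula only in type $A$ or for $p$ large.
\end{enumerate}

\subsection{The fusion ring of the Levi subgroup}

Set
\[
\Lambda=\{\mu\in\X\mid0<\la\mu+\rho,\alpha^\vee\ra<p\text{ for all }\alpha\in\Phi_J\cap\Phi^+\}.
\]
Let $F$ be the free abelian group with basis $([\mu])_{\mu\in\Lambda}$. Define $\psi\colon\Z[\X]^{W_J}\to F$ by
\[
\psi\chi^J(u\cdot\mu)=(-1)^{\ell_J(u)}[\mu]\qquad(u\in W_{J,\af},\ \mu\in\Lambda),
\]
and $\psi\chi^J(\mu)=0$ if $\mu\notin W_{J,\af}\cdot\Lambda$. The kernel of $\psi$ is an ideal, so $F$ is a ring. We write $\sigma$ for the invertible element $[p\varpi]$. Then $F$ is free of finite rank over $\Z[\sigma^{\pm1}]$. We define $\hF$, and convergence in it, as we did for $\hP$.

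By \cite{AP}, $\psi$ sends the indecomposable quantum tilting character of the Levi subalgebra with highest weight $\mu$ to $[\mu]$ if $\mu\in\Lambda$, and to $0$ otherwise. With (Q1) this gives:
\begin{enumerate}
\item[(Q3)] The element $\psi\tau(\lambda)$ is a nonnegative combination of the $[\mu]$ with $\mu\leq\lambda$. The coefficient of $[\lambda]$ is $1$ if $\lambda\in\Lambda$. Multiplication by $\psi\tau(\lambda)$ has a nonnegative matrix in the basis $([\mu])$.
\end{enumerate}

Set $\zeta=e^{i\pi/p}$, and consider the ring morphism
\[
\ev\colon\Z[\X]^{W_J}\to\C[z^{\pm1}],\qquad e^\mu\mapsto\zeta^{\la\mu,2\rho_J^\vee\ra}z^{\deg\mu}.
\]
By Weyl's formula it factors through $\psi$. We have $\ev(\sigma)=z^{pb}$, and
\[
\ev[\mu]=z^{\deg\mu}\prod_{\alpha\in\Phi_J\cap\Phi^+}\frac{\sin(\pi\la\mu+\rho,\alpha^\vee\ra/p)}{\sin(\pi\la\rho,\alpha^\vee\ra/p)}.
\]
The product is positive, and takes finitely many values. Hence the numbers
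\[
D(\lambda):=\ev(\tau(\lambda))|_{z=1}
\]
are nonnegative, their nonzero values are bounded away from $0$, and $D(\lambda)=0$ if and only if $\psi\tau(\lambda)=0$.

\subsection{Limit characters}

For $\xi$ as in (Q2), define $L_\xi\colon\sP_1\to F$ by $L_\xi(P_y)=\psi\chi^J(y\cdot\xi)$. This map commutes with $\sigma$ and extends to the completions. Set $\Delta=\prod_{\alpha\in\Phi^+\smallsetminus\Phi_J}(1-e^{-\alpha})$. Weyl's formula gives $\Delta\chi(\mu)=\sum_{w\in{}^JW}(-1)^{\ell(w)}\chi^J(w\cdot\mu)$. So, for $x$ and $\xi$ as in (Q2),
\begin{equation}\label{eq:weyl}
|W_\xi|\,\psi(\Delta)\,\psi\tau(x\cdot\xi)=L_\xi(\pi(\uN_x)).
\end{equation}

For a tilting character $g$, define integers $m_g(\lambda,\mu)\geq0$ by $g\,\tau(\lambda)=\sum_\mu m_g(\lambda,\mu)\tau(\mu)$.

\begin{lem}\label{lem:f}
\begin{enumerate}
\item For every $J$-dominant weight $\lambda$, the limit
\[
f_\lambda=\lim_{\theta\to\infty}\sigma^{-\theta}\psi\tau(\lambda+\theta p\varpi)
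\]
exists in $\hF$. It vanishes if $\lambda\notin\Lambda$, and the $f_\lambda$ with $\lambda\in\Lambda$ form a topological basis of $\hF$.
\item For $\lambda,\mu\in\Lambda$, the integer $m_g(\lambda+\theta p\varpi,\mu+\theta p\varpi)$ has a constant value $m_g^\infty(\lambda,\mu)$ for $\theta\gg0$. We have
\[
\psi(g)f_\lambda=\sum_{\mu\in\Lambda}m^\infty_g(\lambda,\mu)f_\mu.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\lambda=x\cdot\xi$, with $\lambda$ in the lower closure of the alcove containing $x\cdot0$. Then $x\in{}^JW_\ex$, and $x\in\sT$ if and only if $\lambda\in\Lambda$. The element $\psi(\Delta)$ is $1$ plus terms of negative degree, so it is invertible in $\hF$. Existence and vanishing of the limit now follow from \eqref{eq:weyl} applied to $t^\theta x$, Lemma~\ref{lem:near}(3) and Proposition~\ref{prop:limit}. By (Q3), the family $(f_\lambda)_{\lambda\in\Lambda}$ is unitriangular with respect to $([\lambda])$.

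(2) Apply $\sigma^{-\theta}\psi$ to the decomposition of $g\,\tau(\lambda+\theta p\varpi)$, and work modulo terms of degree $<-d$. By \eqref{eq:finite}, only summands $\tau(\mu+\theta p\varpi)$ with $\mu$ in a fixed finite set contribute. For $\theta$ large each of them contributes $f_\mu$. We conclude using (1).
\end{proof}

\subsection{Restriction to \texorpdfstring{$\SL_2\times\SL_2$}{SL2 x SL2}}

Write $[k]_z=(z^k-z^{-k})/(z-z^{-1})$. Let $\st_k(z)$ be the character of the indecomposable tilting $\SL_2$-module of highest weight $k$ in characteristic $p$. By \cite{Do93} we have $\st_k=[k+1]_z$ for $k<p$, and
\begin{equation}\label{eq:sl2}
\begin{aligned}
\st_{p-1+i}(z)&=[p]_z(z^i+z^{-i})&&(0<i<p),\\
\st_{p-1+i+pj}(z)&=\st_{p-1+i}(z)\,\st_j(z^p)&&(0\leq i<p,\ j\geq0).
\end{aligned}
\end{equation}

\begin{lem}\label{lem:modular}
Assume that there is a morphism $\SL_2\times\SL_2\to G$ whose restrictions to the two diagonal tori are the cocharacters $2\rho_J^\vee$ and $\beta^\vee$. Assume also that $|\la\mu,2\rho_J^\vee\ra|<p$ and $|\deg\mu|<p$ for every weight $\mu$ of every fundamental tilting module $\T(\varpi_i)$. Then, for any dominant $\lambda$, $\ev(\ch\T(\lambda))$ is a nonnegative real combination of the $\st_k(z)$.
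\end{lem}

\begin{proof}
The composition factors of the restriction of $\T(\varpi_i)$ are simple tilting modules, so this restriction is tilting. Every $\T(\lambda)$ is a summand of a tensor product of modules $\T(\varpi_i)$, so its restriction is tilting too. Thus $\ev(\ch\T(\lambda))$ is a sum of terms $\st_j(\zeta)\st_k(z)$. Finally, $\st_j(\zeta)$ is positive for $j<p-1$ and vanishes for $j\geq p-1$ by \eqref{eq:sl2}.
\end{proof}

\section{The case of \texorpdfstring{$\SL_4$}{SL4}}\label{sec:SL4}

Let $G=\SL_4$ and $p\geq5$. We write weights as elements of $\Z^4/\Z(1,1,1,1)$, with $\rho=(3,2,1,0)$. We take $\alpha_*=\alpha_2$ and $\beta^\vee=(1,1,-1,-1)$. Then $\ev$ is evaluation at
\[
\mathrm{diag}(z\zeta,\,z\zeta^{-1},\,z^{-1}\zeta,\,z^{-1}\zeta^{-1}).
\]
Lemma~\ref{lem:modular} applies, using the tensor product of the two standard representations.

\subsection{Evaluation of Weyl characters}

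Set
\[
Q(z)=\frac{[p]_z^2}{z^2+z^{-2}-\zeta^2-\zeta^{-2}}.
\]
This is the product of $[p]_z$ with a symmetric monic Laurent polynomial of degree $p-3$, and $Q(1)>0$.

\begin{lem}\label{lem:det}
If $\mu+\rho=(pk_1+1,\,pk_2+1,\,pk_3,\,pk_4)$, then
\[
\ev\chi(\mu)=-(-1)^{k_1+k_2+k_3+k_4}\,[k_1-k_2]_{z^p}\,[k_3-k_4]_{z^p}\,Q(z).
\]
\end{lem}

\begin{proof}
Write $\chi(\mu)$ as a quotient of determinants. An entry $pk+r$ of $\mu+\rho$ gives the column
\[
(-1)^k(z^{pk+r},z^{-pk-r})\otimes(\zeta^r,\zeta^{-r})\in\C^2\otimes\C^2
\]
in the numerator. Only $r=0$ and $r=1$ occur, so the numerator equals
\[
\pm(-1)^{\sum k_i}(\zeta-\zeta^{-1})^2(z^p-z^{-p})^2\,[k_1-k_2]_{z^p}[k_3-k_4]_{z^p},
\]
with a sign independent of the $k_i$. The denominator is
\[
(\zeta-\zeta^{-1})^2(z-z^{-1})^2(z^2+z^{-2}-\zeta^2-\zeta^{-2}).
\]
To fix the sign take $\mu+\rho=(p+1,1,p,0)$. Then $\chi(\mu)=-\chi((p-2)\varpi_2)$, whose evaluation has leading coefficient $-1$.
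\end{proof}

From here on we work in $W_\af$, with simple reflections $s_0,s_1,s_2,s_3$, and at $v=1$. Set $C_s=1+s$ and
\[
K_0=\{s_1,s_3\},\qquad K_1=\{s_0,s_2\},\qquad C_{K_i}=\prod_{s\in K_i}C_s.
\]
Subscripts of $K$, and of the forms $e_i$ below, are read modulo $2$. For $w\in W$ and $\nu\in\Z\Phi\subset\Z^4$, set
\begin{align*}
e_0(wt_\nu)&=-(-1)^{\ell(w)}(\nu_1-\nu_2)(\nu_3-\nu_4),\\
e_1(wt_\nu)&=(-1)^{\ell(w)}(\nu_1-\nu_4+1)(\nu_2-\nu_3).
\end{align*}
These functions are antisymmetric under left multiplication by $W$. So they define linear forms on the span of the $N_y$ with $y\in W_\af$.

Right multiplication by $s_i$ changes $(-1)^{\ell(w)}$ into its opposite. It exchanges $\nu_i$ and $\nu_{i+1}$ if $i\neq0$, and exchanges $\nu_1+1$ and $\nu_4$ if $i=0$. Antisymmetrizing the two quadratic polynomials, we obtain
\begin{equation}\label{eq:e}
e_i(nC_{K_i})=4e_i(n),\qquad e_{i+1}(nC_{K_i})=2e_i(n).
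\end{equation}

The weights $\xi$ with $\xi+\rho=(p,p,1,1)$ or $(1,1,0,0)$ have stabilizer $\la K_0\ra$. The weight with $\xi+\rho=(p,1,1,0)$ has stabilizer $\la K_1\ra$. Let $\xi$ be one of these weights, with stabilizer $\la K_i\ra$. By Lemma~\ref{lem:det}, $\ev\chi(y\cdot\xi)$ takes the value $Q(1)e_i(y)$ at $z=1$. Hence by (Q2), if $y\in{}^SW_\ex\cap W_\af$ has both elements of $K_i$ as right descents, then
\begin{equation}\label{eq:pos}
Q(1)\,e_i(\uN_y)=4D(y\cdot\xi)\geq0.
\end{equation}

\subsection{Concavity}

Set $x_0=s_0s_1s_3$ and $x_k=x_{k-1}\prod_{s\in K_k}s$ for $k\geq1$. In these words, two consecutive occurrences of a letter are separated by both of its neighbours in the Dynkin diagram. So the words are reduced, and admit only commutation moves. In particular $x_k$ has left descent set $\{s_0\}$, so that it lies in ${}^SW_\ex$, and it has right descent set $K_k$.

\begin{prop}\label{prop:concave}
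For every $k\geq0$ we have $e_k(\uN_{x_k})\leq4(k+1)$.
\end{prop}

\begin{proof}
Recall from \cite{KL} and \cite[\S3]{So97} that $\uN_xC_s=2\uN_x$ if $xs<x$, and that otherwise
\[
\uN_xC_s=\uN_{xs}+\sum_{y<x,\ ys<y}\mu(y,x)\uN_y,
\]
where the terms with index outside ${}^SW_\ex$ are omitted. The product $\uN_{x_k}C_{K_{k+1}}$ is therefore a nonnegative combination of elements $\uN_y$, all having the elements of $K_{k+1}$ as right descents. It contains $\uN_{x_{k+1}}$.

We claim that it also contains $\uN_{x_{k-1}}$ if $k\geq1$. Write $K_{k+1}=\{s,s'\}$ and $K_k=\{r,r'\}$, and set $y=x_{k-1}$, so that $x_k=yrr'$. The product $\uN_{x_k}C_s$ contains $\uN_{x_ks}$. As $ys'<y$ and $x_kss'>x_ks$, it suffices to show that $\mu(y,x_ks)=1$.

The product $sr$ has order $3$. Each of $y$, $yr$, $x_k$ and $x_ks$ has exactly one of $s,r$ as a right descent. So the right star operation for $\{s,r\}$ sends $y$ to $yr$, and $x_ks$ to $x_k$. Since $y^{-1}x_ks\notin\la s,r\ra$, it preserves the coefficient $\mu$ of this pair \cite[Theorem~4.2]{KL}. Hence $\mu(y,x_ks)=\mu(yr,yrr')=1$, proving the claim.

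Set $E_k=\frac14e_k(\uN_{x_k})$ and $E_{-1}=0$. By \eqref{eq:e},
\[
e_{k+1}(\uN_{x_k}C_{K_{k+1}})=4e_{k+1}(\uN_{x_k})=e_{k+1}(\uN_{x_k}C_{K_k})=2e_k(\uN_{x_k}).
\]
Together with the claim and \eqref{eq:pos}, this gives $2E_k\geq E_{k+1}+E_{k-1}$ for $k\geq0$. Finally $\uN_{x_0}=\uN_{s_0}C_{K_0}=(N_{s_0}+N_e)C_{K_0}$, with $e_0(N_{s_0})=1$ and $e_0(N_e)=0$. So $E_0=1$, and concavity gives $E_k\leq k+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

We have $\la\lambda+\rho,\alpha_0^\vee\ra=ap+n-3<p^2$, so it remains to compare the characters.

First let $n=4$. On $\rho$-shifted weights, the element $g=s_1s_3s_0s_2$ acts by
\[
(\mu_1,\mu_2,\mu_3,\mu_4)\mapsto(\mu_3,\,\mu_4+p,\,\mu_1-p,\,\mu_2),
\]
so $g^2$ is the translation by $p(-1,1,-1,1)$. Set $k=2a-2$, so that $x_k=s_0g^{a-1}s_1s_3$. Take $\xi+\rho=(p,p,1,1)$ if $a$ is odd, and $\xi+\rho=(1,1,0,0)$ if $a$ is even. In both cases
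\[
x_k\cdot\xi+\rho=(ap+1,\,ap,\,1,\,0)=\lambda+\rho.
\]
By \eqref{eq:pos} and Proposition~\ref{prop:concave}, we deduce that
\begin{equation}\label{eq:upper}
D(\lambda)\leq(k+1)\,Q(1).
\end{equation}

By (Q2) and Lemma~\ref{lem:det}, we can write
\[
\ev\tau(\lambda)=Q(z)\sum_jr_j\,\st_j(z^p)\qquad\text{with }r_j\in\Z.
\]
By (Q3) the left-hand side has degree $\deg\lambda=2p-4+pk$ and positive leading coefficient. So $r_k\geq1$.

The polynomial $Q$ is a combination of the $\st_{p-1+i}$ with $0\leq i\leq p-3$, in which $\st_{2p-4}$ has coefficient $1$. By \eqref{eq:sl2}, $r_j$ is thus the coefficient of $\st_{2p-4+pj}$ in $\ev\tau(\lambda)$.

Suppose that $\tau(\lambda)=\ch\T(\lambda)$. Then all the $r_j$ are nonnegative by Lemma~\ref{lem:modular}, so $D(\lambda)\geq\st_k(1)Q(1)$. But $p+1\leq k\leq2p-4$, so $\st_k(1)=2p>k+1$. This contradicts \eqref{eq:upper}.

Now let $n>4$. Keeping only the weight spaces in $\lambda+\Z\alpha_1+\Z\alpha_2+\Z\alpha_3$ turns $\T(\lambda)$ and $\T_q(\lambda)$ into the indecomposable tilting modules of highest weight $\lambda$ for the corresponding Levi subgroup; see \cite[Proposition~1.5]{Do93} and \cite[\S4.2]{Do98}. These have different characters by the case $n=4$. \qed

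\section{A recurrence theorem}\label{sec:rec}

\subsection{Statement}

We return to an arbitrary root system and an arbitrary simple root $\alpha_*$. Let $n$ be the index of $\Z\varpi\oplus\Z\Phi_J$ in $\X$.

\begin{thm}\label{thm:rec}
There exists $x\in\sT$ such that the elements $Y_\theta=\pi(\uN_{t^\theta x})\in\sP_1$ satisfy
\[
Y_{\theta+n}+Y_{\theta-n}=(\sigma^n+\sigma^{-n})\,Y_\theta\qquad\text{for }\theta\gg0.
\]
\end{thm}

This statement does not involve any prime. To prove it we fix one large auxiliary prime $p>\max(h,|\Phi^+|)$, and use the notation of Section~\ref{sec:tilt}. We set $g_i=\tau(\varpi_i)$, where $\varpi_i$ runs over the fundamental weights, and
\[
g=\sum_ig_i,\qquad m^\infty=m_g^\infty,\qquad\kappa(z)=\ev(g).
\]
The character $g$ is self-dual and $W_J$-invariant. Hence $\kappa(z)=\kappa(z^{-1})$, and in particular $\kappa'(1)=0$.

\subsection{Reduction to a finite matrix}

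\begin{lem}\label{lem:PF}
There are a nonempty subset $\Lambda_0\subset\Lambda$, stable under translation by $\Z p\varpi$, and functions $\phi,\phi'\colon\Lambda_0\to\mathbb{R}$ with the following properties.
\begin{enumerate}
\item There is an integer $d_1$ such that, if $\lambda\in\Lambda_0$ and $m^\infty(\lambda,\mu)\neq0$, then $\mu\in\Lambda_0$ and $|\deg\lambda-\deg\mu|\leq d_1$.
\item The function $\phi$ is positive and $p\varpi$-periodic, and $\phi'(\lambda+p\varpi)=\phi'(\lambda)-pb\,\phi(\lambda)$.
\item For $\eta\in\{\phi,\phi'\}$ and $\mu\in\Lambda_0$, we have $\sum_{\lambda\in\Lambda_0}\eta(\lambda)m^\infty(\lambda,\mu)=\kappa(1)\eta(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose representatives $\lambda_1,\dots,\lambda_r$ for $\Lambda/\Z p\varpi$. Both $([\lambda_i])$ and $(f_{\lambda_i})$ are bases of $\hF$ over $\Z(\!(\sigma^{-1})\!)$. Define matrices $B^0$ and $B$ by
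\[
\psi(g)[\lambda_i]=\sum_jB^0_{ij}[\lambda_j],\qquad\psi(g)f_{\lambda_i}=\sum_jB_{ij}f_{\lambda_j}.
\]
They are conjugate, and their entries have nonnegative coefficients. The entries of $B^0$ are Laurent polynomials, and $B_{ij}=\sum_km^\infty(\lambda_i,\lambda_j+kp\varpi)\sigma^k$.

Consider the oriented graph with an edge $i\to j$ whenever $B_{ij}\neq0$. Every vertex has an outgoing edge. Choose a strongly connected component from which no edge leaves. Let $B^1$ be the corresponding block of $B$, and $\Lambda_0\subset\Lambda$ the corresponding subset. For all $N\geq1$ we have, coefficientwise,
\begin{equation}\label{eq:trace}
\tr((B^1)^N)\leq\tr(B^N)=\tr((B^0)^N).
\end{equation}
Every edge of the component lies on a cycle, and the right-hand side is a Laurent polynomial. So the entries of $B^1$ are Laurent polynomials, which proves (1).

Now substitute $\sigma=z^{pb}$. The vector $(\ev f_{\lambda_i})$, restricted to the component, is a nonzero eigenvector of $B^1$ over $\C(\!(z^{-1})\!)$ with eigenvalue $\kappa(z)$. So $\det(\kappa(z)-B^1)=0$ identically. For real $z>0$, the nonnegative matrix $B^0$ has the positive eigenvector $(\ev[\lambda_i])$, hence has spectral radius $\kappa(z)$. By \eqref{eq:trace}, the spectral radius of $B^1$ is at most $\kappa(z)$.

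Thus $\kappa(z)$ is the Perron--Frobenius eigenvalue of the irreducible matrix $B^1$. It is simple, so it has a positive left eigenvector $(\phi_i(z))$ depending analytically on $z$. Set $\phi_z(\lambda_i+kp\varpi)=\phi_i(z)z^{-kpb}$. Then
\[
\sum_{\lambda\in\Lambda_0}\phi_z(\lambda)m^\infty(\lambda,\mu)=\kappa(z)\phi_z(\mu).
\]
We take for $\phi$ and $\phi'$ the value and the derivative of $\phi_z$ at $z=1$. Property (3) holds for $\phi'$ because $\kappa'(1)=0$.
\end{proof}

\subsection{Absence of other summands}

A product $g\,\tau(\lambda)$ may have summands far away from $\lambda$, which the limit does not see. We show that $\psi$ eventually kills all of them.

\begin{prop}\label{prop:exact}
If $\lambda\in\Lambda_0$ has sufficiently large degree, then for all $i$
\[
\psi(g_i)\,\psi\tau(\lambda)=\sum_{\mu\in\Lambda_0}m_{g_i}^\infty(\lambda,\mu)\,\psi\tau(\mu).
\]
\end{prop}

\begin{proof}
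By Lemma~\ref{lem:PF}(1), up to translation there are finitely many pairs $(\lambda,\mu)$ with $\lambda\in\Lambda_0$ and $m^\infty(\lambda,\mu)\neq0$. By Lemma~\ref{lem:f}(2) we can choose $d_0$ such that, for all such pairs with $\deg\lambda\geq d_0$, both weights are dominant and $m_{g_i}(\lambda,\mu)=m_{g_i}^\infty(\lambda,\mu)$ for all $i$. Let $\Lambda_0^+=\{\lambda\in\Lambda_0\mid\deg\lambda\geq d_0\}$. For $\lambda\in\Lambda_0^+$ we then have
\[
\kappa(1)D(\lambda)=\sum_{\mu\in\Lambda_0}m^\infty(\lambda,\mu)D(\mu)+\delta(\lambda),
\]
where $\delta(\lambda)\geq0$ is the sum of the numbers $D(\mu)$ over the remaining summands $\tau(\mu)$ of $g\,\tau(\lambda)$. Since $D(\mu)=0$ implies $\psi\tau(\mu)=0$, it suffices to show that $\delta(\lambda)=0$ for all but finitely many $\lambda\in\Lambda_0^+$.

For $N\geq1$, set $\eta_N=\max(0,N\phi+\phi')$. By Lemma~\ref{lem:PF}(2) this function has finite support in $\Lambda_0^+$. By Lemma~\ref{lem:PF}(1) and (3), for $\mu\in\Lambda_0$ with $\deg\mu\geq d_0+d_1$ we have
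\[
\sum_{\lambda\in\Lambda_0^+}\eta_N(\lambda)m^\infty(\lambda,\mu)\geq\kappa(1)\eta_N(\mu).
\]
Multiplying the equation defining $\delta(\lambda)$ by $\eta_N(\lambda)$ and summing, we obtain
\[
\sum_{\lambda\in\Lambda_0^+}\eta_N(\lambda)\delta(\lambda)\leq\kappa(1)\sum_{\substack{\lambda\in\Lambda_0^+\\ \deg\lambda<d_0+d_1}}\eta_N(\lambda)D(\lambda).
\]
The sum on the right runs over a finite set independent of $N$. Dividing by $N$ and letting $N\to\infty$ shows that $\sum_{\lambda\in\Lambda_0^+}\phi(\lambda)\delta(\lambda)$ is finite. The values of $\phi$ and the nonzero values of $\delta$ are bounded away from $0$, so only finitely many terms are nonzero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rec}}

\textit{Step 1.} The product $\tau(\varpi)\tau(\lambda)$ contains $\tau(\lambda+\varpi)$, so $\Lambda_0+\varpi\subset\Lambda_0$. For $\lambda\in\Lambda_0$ and $\alpha\in\Phi^+\smallsetminus\Phi_J$, the integer $\la\lambda+k\varpi+\rho,\alpha^\vee\ra$ is divisible by $p$ for exactly one class of $k$ modulo $p$. Since $p>|\Phi^+|$, the set $\Lambda_0$ contains a regular weight $\lambda=x\cdot\xi$, with $x\in\sT$ and $\xi$ in the open fundamental alcove.

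As $p$ does not divide $|\X/\Z\Phi|$, the stabilizer of $\xi$ in $W_\ex$ is trivial, so $L_\xi$ is injective. By \eqref{eq:weyl}, it is enough to prove the recurrence for
\[
y_\theta=\psi\tau(\lambda+\theta p\varpi)\in F.
\]

\textit{Step 2.} The $g_i$ generate $\Z[\X]^W$ as a ring. So the finite combinations of the $f_\mu$ with $\mu\in\Lambda_0$ form a $\Z[\X]^W$-module. By Proposition~\ref{prop:exact}, the linear map $f_\mu\mapsto\psi\tau(\mu)$ commutes with the action of any given element of $\Z[\X]^W$ in sufficiently large degrees.

For $\nu\in\X$ we have $n\nu\in k(\nu)\varpi+\Z\Phi_J$, where $k(\nu)=n\deg(\nu)/b$. Let $O=W\varpi\cup(-W\varpi)$ and
\[
\Gamma(U)=\sum_{\nu\in O}U^{k(\nu)}\in\Z[U^{\pm1}].
\]
The exponents lie in $[-n,n]$, and $n$ is one of them. Translations by $p\Z\Phi_J$ do not change $\psi\chi^J(\mu)$. So for each $j\geq1$, the $W$-invariant element $\sum_{\nu\in O}e^{jpn\nu}$ acts on $\hF$ as $\Gamma(\sigma^j)$. Since $\sigma f_\mu=f_{\mu+p\varpi}$, we deduce that
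\[
\Gamma(\sigma^j)\,y_\theta=\sum_{\nu\in O}y_{\theta+jk(\nu)}\qquad\text{for $\theta$ large (depending on $j$).}
\]

\textit{Step 3.} Let $U$ act by the shift $\theta\mapsto\theta+1$ on germs at $+\infty$ of sequences in $F\otimes_{\Z[\sigma^{\pm1}]}\Q(\sigma)$. The annihilator of $(y_\theta)$ in $\Q(\sigma)[U^{\pm1}]$ contains all the elements $\Gamma(U^j)-\Gamma(\sigma^j)$. Let $I$ be a generator of this ideal.

The polynomial $I$ divides $\Gamma(U)-\Gamma(\sigma)$. The latter has simple roots, because $\sigma$ is transcendental while the roots of $\Gamma'$ are algebraic over $\Q$. If $u$ is a root of $I$, then the multisets $\{u^{k(\nu)}\}$ and $\{\sigma^{k(\nu)}\}$ have the same power sums, so they coincide. Hence $u^n=\sigma^k$ and $\sigma^n=u^{k'}$ for some $k,k'\in[-n,n]$. This gives $kk'=n^2$, and so $u^n=\sigma^{\pm n}$. Therefore $I$ divides $U^n+U^{-n}-\sigma^n-\sigma^{-n}$, as required. \qed

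\section{Counterexamples in large characteristic}\label{sec:large}

\subsection{A criterion}

Let $\mathfrak g$ be the complex simple Lie algebra with root system $\Phi$, and write $\mathfrak g=\bigoplus_k\mathfrak g_k$ for its grading by $\varpi^\vee$. Let $\mathfrak s\subset\mathfrak g_0$ be a principal $\mathfrak{sl}_2$-subalgebra with semisimple element $2\rho_J^\vee$. We consider the following condition:
\begin{equation}\label{eq:H}
\text{for some $k>0$, the space $\mathfrak g_k$ contains a nonzero $\mathfrak s$-invariant vector.}
\end{equation}

The centralizer of $\mathfrak s$ in $\mathfrak g$ is reductive, and its degree-$0$ part is the center $\C\varpi^\vee$ of $\mathfrak g_0$. So it has rank $1$. Under \eqref{eq:H} it is isomorphic to $\mathfrak{sl}_2$, with coroot $2\varpi^\vee/k$. We take this coroot for $\beta^\vee$. We obtain a morphism from $\SL_2\times\SL_2$ to the complex group, restricting to $2\rho_J^\vee$ and $\beta^\vee$ on the diagonal tori. It can be defined over a number field, so it has a reduction modulo $p$ for all large $p$. Thus Lemma~\ref{lem:modular} applies for all large $p$.

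\begin{prop}\label{prop:criterion}
Assume \eqref{eq:H}, and set $c=\la\varpi,\alpha_0^\vee\ra/\la\varpi,\beta^\vee\ra$. There is a constant $C$ such that, for all large $p$, some dominant weight $\lambda$ satisfies $\la\lambda+\rho,\alpha_0^\vee\ra\leq cp^2+Cp$ and $\ch\T(\lambda)\neq\tau(\lambda)$.
\end{prop}

\begin{proof}
Let $x$ be as in Theorem~\ref{thm:rec}. After replacing $x$ by some $t^\theta x$, we can assume that $x\in{}^SW_\ex$ and that the recurrence holds for $\theta\geq n$. The element $x$ is independent of $p$, and so are all the constants below. For $p$ large and $j\geq0$, set
\[
\lambda_j=x\cdot0+jnp\varpi\in\Lambda,\qquad A_j=(z-z^{-1})\ev\tau(\lambda_j),\qquad d=nbp.
\]
Since $\ev(\Delta)\neq0$, Theorem~\ref{thm:rec} and \eqref{eq:weyl} give $A_{j+1}+A_{j-1}=(z^d+z^{-d})A_j$ for $j\geq1$. Therefore
\begin{equation}\label{eq:solve}
(z^d-z^{-d})A_j=z^{jd}(A_1-z^{-d}A_0)-z^{-jd}(A_1-z^dA_0).
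\end{equation}

The cocharacter $\beta^\vee$ is conjugate to $-\beta^\vee$, so the exponents in $A_j$ are at most $\deg\lambda_j+1$ in absolute value. Moreover $\deg\lambda_j=jd+O(p)$. Hence there is a constant $C_1$ such that \eqref{eq:solve} has no term $z^k$ with
\[
|k|<N_j:=\deg\lambda_j+1-C_1p.
\]

Choose $j$ minimal such that $r:=\deg\lambda_j+1-p^2$ exceeds $C_1p$. Then $r=O(p)$, so for $p$ large we have $r<p^2$ and $N_j>p^2\geq d$. Also $jnp=p^2/b+O(p)$, so that
\[
\la\lambda_j+\rho,\alpha_0^\vee\ra=cp^2+O(p).
\]

Suppose that $\tau(\lambda_j)=\ch\T(\lambda_j)$, and write $A_j=\sum_ka(k)z^k$. By Lemma~\ref{lem:modular}, $\ev\tau(\lambda_j)$ is a nonnegative combination of the $\st_k$. For $k>0$, the number $a(k)$ is the coefficient of $[k]_z$ in this combination. So $a(k)\geq0$ for $k>0$, and $a(-k)=-a(k)$.

The vanishing in \eqref{eq:solve} implies that $a(k)=a(k-2d)$ for $0<k<N_j$. Subtracting $2d$ repeatedly, we see that each such $a(k)$ equals some $a(k')$ with $k'\leq0$, and so is nonpositive. Hence
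\[
a(k)=0\qquad\text{for }0<k<N_j.
\]

On the other hand, $\ev\tau(\lambda_j)$ has degree $p^2+r-1$ by (Q3), so $\st_{p^2+r-1}$ occurs in it with a positive coefficient. Write $r=r_1p+r_0$ with $0\leq r_0,r_1<p$. By \eqref{eq:sl2}, the character $\st_{p^2+r-1}$ is the sum of the distinct Weyl characters $[p^2\pm r_1p\pm r_0]_z$. In particular it contains $[p^2-r]_z$. So $a(p^2-r)>0$, although $0<p^2-r<N_j$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

In type $A_m$ with $m\geq3$, Theorem~\ref{thm:A} with $a=(p+3)/2$ gives the statement with $c=1/2$. The remaining assertions follow from Proposition~\ref{prop:criterion} and the table below, where simple roots are numbered as in Bourbaki. The fourth column gives a graded piece $\mathfrak g_k$, up to dualizing tensor factors, and the fifth gives the dimensions of its irreducible $\mathfrak s$-summands. In each line one of these dimensions is $1$, so \eqref{eq:H} holds. We have $c=k\la\varpi,\alpha_0^\vee\ra/(2\la\varpi,\varpi^\vee\ra)$.
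\[
\begin{array}{l|c|l|l|l|c}
\Phi&\alpha_*&\Phi_J&\mathfrak g_k&\mathfrak s\text{-summands}&c\\ \hline
A_{2r-1}&\alpha_r&A_{r-1}A_{r-1}&\mathfrak g_1=\C^r\otimes\C^r&2r-1,\dots,3,1&1/r\\
B_m\ (m\geq4)&\alpha_4&A_3B_{m-4}&\mathfrak g_2=\bigwedge^2\C^4&5,1&1/2\\
C_3&\alpha_3&A_2&\mathfrak g_1=S^2\C^3&5,1&2/3\\
C_m\ (m\geq4)&\alpha_3&A_2C_{m-3}&\mathfrak g_2=S^2\C^3&5,1&2/3\\
D_m\ (m\geq4)&\alpha_1&D_{m-1}&\mathfrak g_1=\C^{2m-2}&2m-3,1&1/2\\
E_6&\alpha_4&A_2A_2A_1&\mathfrak g_2=\C^3\otimes\C^3&5,3,1&1/2\\
E_7&\alpha_7&E_6&\mathfrak g_1=\C^{27}&17,9,1&1/3\\
E_8&\alpha_1&D_7&\mathfrak g_2=\C^{14}&13,1&1/2\\
F_4&\alpha_4&B_3&\mathfrak g_1=\C^8&7,1&1/2
\end{array}
\]
This covers every type allowed in the theorem. \qed

\end{document}
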